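\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\NN}{\mathcal{N}}
\DeclareMathOperator{\Tr}{Tr}

\title{Hermitian surfaces, and the quasi-extremisers of\\ Wolff's discrete Kakeya estimate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\F$ be any field, let $\LL$ consist of $N^2$ lines in $\F^3$ with at most $N$ in any plane, and let $S$ be a set with at least $N$ points on each of these lines. Wolff's estimate $|S|\gtrsim N^{5/2}$ is attained by the Heisenberg example, whose lines lie on a Hermitian surface. Our first result is the corresponding inverse theorem: if
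\[ |S|\le cN^{8/3}, \]
then almost all the lines lie on Hermitian surfaces of total degree $O(|S|/N^2)$. In particular, a quasi-extremiser for Wolff's estimate is carried by boundedly many Hermitian surfaces. The exponent $8/3$ is sharp. Our second result, on which the first depends, identifies the Hermitian surfaces among all irreducible surfaces, however singular, from a coarse count of their lines and of the points where these lines meet.
\end{abstract}

\section{Introduction}

Let $\F$ be a field and $N$ a positive integer. By a \textbf{Wolff configuration} of size $N$ we mean a family $\LL$ of $N^2$ lines in $\F^3$, at most $N$ of which lie in any plane, together with a finite set $S\subseteq\F^3$ having at least $N$ points on each line of $\LL$. Wolff's hairbrush argument, given in \cite{Wolff} for $N=|\F|$ (see also \cite{MT}), yields
\begin{equation}\label{eq:wolff}
|S|\gtrsim N^{5/2}.
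\end{equation}
In characteristic zero one has $|S|\gtrsim N^3$, as was conjectured by Bourgain and proved by Guth and Katz \cite{GK}. In general, however, \eqref{eq:wolff} cannot be improved. For $N=q^2$ it is attained by the points and lines over $\F_{q^2}$ of the surface
\begin{equation}\label{eq:heis}
z-z^q+xy^q-yx^q=0 .
\end{equation}
This is the \textbf{Heisenberg example} of Katz, {\L}aba and Tao \cite{KLT}, in the form given by Mockenhaupt and Tao \cite{MT}. It has been the model obstruction in work on the three-dimensional Kakeya problem, up to and including the solution by Wang and Zahl \cite{WZ}; see \cite{Guth}. The purpose of this paper is to show that, over fields, it is the only obstruction at the exponent $5/2$, and indeed at every exponent below $8/3$.

\textbf{Joints and planar structure.} Suppose that a typical point of $S$ lies on $r$ lines of $\LL$, so that $r|S|\gtrsim N^3$. If most triples of these lines have independent directions, then Zhang's theorem on joints with multiplicities \cite{Zhang} gives $r^{3/2}|S|\lesssim N^3$, and so $|S|\gtrsim N^3$. In a small configuration, therefore, the lines through a point tend to lie in a plane, and the problem is to understand how these planes fit together. Carbery and Iliopoulou \cite{CI} took up a question of this kind for joints in $\mathbb R^3$. They deduced a Kakeya-type inequality from a structure theorem, according to which the troublesome joints can be shared out among planes that do not interact. Their method depends on the topology of $\mathbb R^3$, and their inequality fails over finite fields. In positive characteristic there is also a phenomenon which no estimate for joints can detect. On the surface \eqref{eq:heis} concurrent lines are always coplanar, but their plane turns as the point moves along a line.

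\textbf{Flexy surfaces and Hermitian surfaces.} The closest earlier result is that of Ellenberg and Hablicsek \cite{EH}. They showed that if $|S|$ is a small enough multiple of $N^3$, then many of the lines lie on a \emph{flexy} surface, that is, one whose second fundamental form vanishes identically. Flexy surfaces are plentiful in characteristic $p$. For instance, every smooth surface $\sum x_iG_i^p=0$ is flexy when $p>2$. So this does not identify the configuration. Hermitian surfaces, for their part, have several characterisations by \emph{exact} properties: through generalised quadrangles \cite{BL}, through their number of rational points \cite{HK}, and as the smooth surfaces of degree $d\ge4$ with $d^2(d^2-3d+3)$ lines \cite{PRS}. See also \cite{Kollar,BPRS}. These do not apply to our problem, where all quantities are known only up to constants and the surfaces which arise may be singular.

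\bigskip

\textbf{Notation.} We write $A\lesssim B$ or $B\gtrsim A$ if $A\le CB$ for an absolute constant $C$, and $A\lesssim_\epsilon B$ if $C$ may depend on $\epsilon$. No constant depends on the field. The algebraic closure of $\F$ is denoted by $k$, and its characteristic by $p\ge0$. Surfaces are reduced and are taken in $\PP^3=\PP^3(k)$, and a line of $\F^3$ is identified with the line that it spans in $\PP^3$. If $A$ is a vector or a matrix, then $A^{(q)}$ is obtained by raising each entry to the power $q$.

\bigskip

1.1. \textbf{Statement of results.} We begin with the surfaces in question.

\begin{definition}
Suppose that $p>0$ and that $q>1$ is a power of $p$. A \emph{Hermitian surface of order $q$} is the image of
\[ x_0^{q+1}+x_1^{q+1}+x_2^{q+1}+x_3^{q+1}=0 \]
under a projective transformation of $\PP^3$.
\end{definition}

The closure of \eqref{eq:heis} is such a surface, by Lemma~\ref{lem:herm} below. Our main result is the following.

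\begin{theorem}\emph{\textbf{(Inverse Kakeya theorem)}}\label{thm:main}
For each $0<\epsilon<1$ there is $c_\epsilon>0$ with the following property. Let $(\LL,S)$ be a Wolff configuration of size $N$ over any field, and suppose that
\[ |S|\le c_\epsilon N^{8/3}. \]
Then $p>0$, and all but at most $\epsilon N^2$ lines of $\LL$ lie on Hermitian surfaces $X_1,\dots,X_s$ whose orders satisfy
\[ q_i\gtrsim N^{1/2}\qquad\text{and}\qquad q_1+\dots+q_s\lesssim_\epsilon \frac{|S|}{N^2}. \]
\end{theorem}

Suppose, for instance, that $|S|\le AN^{5/2}$ and that $N\ge (A/c_\epsilon)^6$. Then $s\lesssim_\epsilon A$ and $N^{1/2}\lesssim q_i\lesssim_\epsilon AN^{1/2}$. This describes the quasi-extremisers of \eqref{eq:wolff}, with linear dependence on $A$. In Wolff's original setting the surfaces can be written down over the ground field.

\begin{corollary}\label{cor:finite}
Let $\LL$ consist of $Q^2$ lines in $\F_Q^3$, at most $Q$ in any plane, and suppose that their union $S$ has at most $c_\epsilon Q^{8/3}$ points. Then $Q=q^2$ is a square, and all but at most $\epsilon Q^2$ of the lines lie on $O_\epsilon(|S|/Q^{5/2})$ surfaces of the form
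\[ \sum_{i,j}a_{ij}x_ix_j^q=0,\qquad (a_{ij})\in GL_4(\F_Q),\quad a_{ji}=a_{ij}^q . \]
\end{corollary}

In particular, $|S|\gtrsim Q^{8/3}$ whenever $Q$ is not a square. A construction from \cite{EH} shows that the threshold in these results is the right one.

\begin{proposition}\label{prop:sharp}
For every prime power $q$ there is a Wolff configuration of size $N=q^3$ over $\F_{q^3}$, with $|S|=N^{8/3}$, such that each plane or Hermitian surface $X$ contains at most $2N^{2/3}\deg X$ of its lines.
\end{proposition}

To cover half of these lines by Hermitian surfaces one needs total degree $\gtrsim N^{4/3}$, whereas $|S|/N^2=N^{2/3}$.

Most of the work goes into our other main result, which concerns a single surface.

\begin{definition}
A point of a surface $X$ is an \emph{$m$-star} if it is a smooth point of $X$ and lies on at least $m$ lines contained in $X$.
\end{definition}

\begin{theorem}\emph{\textbf{(Rigidity theorem)}}\label{thm:rigid}
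Let $X\subseteq\PP^3$ be an irreducible surface of degree $d\ge2$, and let $m\ge100\sqrt d$ be an integer. Suppose that $X$ contains at least $md^2$ lines, each of which carries at least $md$ $m$-stars. Then $p>0$ and $X$ is a Hermitian surface.
\end{theorem}

\begin{example}
A Hermitian surface of order $q$ has $(q+1)(q^3+1)$ lines, and each carries $q^2+1$ points at which $q+1$ lines meet (see \cite{BPRS}). For large $q$ it thus satisfies the hypotheses with $m=d-2$. The theorem says that no other surface can reach even $m\approx100\sqrt d$. The square root cannot be replaced by a smaller power; see Remark~\ref{rem:sharp}.
\end{example}

\begin{remark}
Theorem~\ref{thm:detailed} below is a more detailed version of Theorem~\ref{thm:main}. It allows any number $L\ge N$ of lines and makes no assumption about planes.
\end{remark}

\begin{remark}
We do not classify the configurations with $N^{8/3}\lesssim|S|\lesssim N^3$. Examples with $|S|=N^{3-1/j}$ are given in \cite{EH} for every $j\ge2$. Our results also concern fields only. Over the ring $\F_p[t]/(t^2)$, Katz and Zahl \cite{KZ} found a different near miss at the exponent $5/2$.
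\end{remark}

1.2. \textbf{Outline of the paper.} Section~\ref{sec:pre1} explains the idea behind the rigidity Theorem~\ref{thm:rigid} and collects the tools for its proof, which occupies Section~\ref{sec:rigid}. Some routine facts on Hasse derivatives are verified in Appendix~\ref{app}. Section~\ref{sec:pre2} contains the degree reduction which takes us from configurations to surfaces. Theorem~\ref{thm:main}, Corollary~\ref{cor:finite} and Proposition~\ref{prop:sharp} are proved in Section~\ref{sec:main}.

\section{Preliminaries for the rigidity Theorem~\ref{thm:rigid}}\label{sec:pre1}

\subsection{Scheme of the proof}

The tangent plane to $\sum x_i^{q+1}=0$ at a point $P$ has coefficient vector $P^{(q)}$. So the Gauss map of a Hermitian surface is the $q$-th power of a \emph{linear} map. We shall prove that the Gauss map of $X$ has this form.

The stars are so numerous that a function of moderate degree which vanishes at all of them vanishes on $X$. Applying this to derivatives, we find that the Gauss map is the $q$-th power of some map $\phi$, where $q\gtrsim m$. This extends the flat point argument of \cite{GK,EH} to high order, and parallels the theory of non-classical curves \cite{SV,Hefez}.

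The tangent planes along a line of $X$ lie in a pencil, so $\phi$ sends the lines of $X$ to lines. By the same principle, it sends \emph{every} tangent line to a line, up to an error of order about $m$. An infinitesimal form of the fundamental theorem of projective geometry then shows that $\phi$ is projective to that order. On a line of $X$ the degree of $\phi$ is at most $d/q$, which is much smaller than $m$. Hence $\phi$ is exactly projective on such a line.

It remains to pass from the lines to the surface. The preimage of a plane under $\phi$ is a curve with very many $m$-secants. These secants sweep out cones of degree $O(d/m)$, and a comparison of two cones shows that the curve is planar. The linearity of $\phi$ then follows on restricting to a single hairbrush.

\subsection{Hermitian surfaces}

The next lemma is classical. The proof of its first part is that of Lang's theorem \cite{Lang}.

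\begin{lemma}\label{lem:herm}
Let $q>1$ be a power of $p$.
\begin{enumerate}[{\rm (i)}]
\item The Hermitian surfaces of order $q$ are exactly the surfaces $x^TAx^{(q)}=0$ with $A\in GL_4(k)$. They are smooth and irreducible, and distinct points have distinct tangent planes.
\item If $x$ lies on two lines of such a surface, then $A^{(q)}x^{(q^2)}$ is proportional to $A^Tx$. Any line contains at most $q^2+1$ points $x$ of this kind.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The substitution $x\mapsto Bx$ replaces $A$ by $B^TAB^{(q)}$. As a function of $B$, this has the bijective differential $\dot B\mapsto\dot B^TA$ at the identity. So every orbit is open in the irreducible variety $GL_4(k)$, and there is only one orbit. The gradient of the form is $Ax^{(q)}$, which gives the other assertions.

(ii) Put $\langle x,y\rangle=x^TAy^{(q)}$. If the line through $x$ and $y$ lies on the surface, then expanding $\langle x+ty,x+ty\rangle=0$ gives $\langle y,x\rangle=\langle x,y\rangle=0$. Thus the planes $\{y:\langle y,x\rangle=0\}$ and $\{y:\langle x,y\rangle=0\}$ both contain the two lines, and so they coincide. Their coefficient vectors are $Ax^{(q)}$ and $(A^Tx)^{(1/q)}$, which proves the first assertion. In coordinates for which $A=I$ it says that $x\in\PP^3(\F_{q^2})$, and this proves the second.
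\end{proof}

\subsection{Calculus on a surface}\label{sec:calc}

Let $f\in k[x,y,z]$ be irreducible of degree $d$, with $f_z\neq0$. Let $X$ be the corresponding surface, let
\[ U=\{P\in k^3: f(P)=0,\ f_z(P)\ne0\}, \]
and let $k[U]$ be the ring of regular functions on $U$. At $P\in U$ the pair $w=(x-x(P),y-y(P))$ is a system of local coordinates. Each $u\in k[U]$ therefore has a Taylor series, which we write as
\[ u(P+w)=\sum_{a\in\mathbb N^2}D^au(P)\,w^a . \]
The \emph{Hasse derivative} $D^au$ belongs to $k[U]$, and its Taylor series is the coefficient of $v^a$ in $u(P+w+v)$. We write $u_x,u_y$ for the first derivatives, and $O(w^j)$ for terms of total degree at least $j$. We also put
\[ u^{[j]}(v)=\sum_{|a|=j}D^au\;v^a,\qquad du=u^{[1]}. \]
If $du=0$, then $u$ is constant when $p=0$, and is a $p$-th power in $k[U]$ when $p>0$. If $q$ is a power of $p$, then
\begin{equation}\label{eq:frob}
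D^{qa}(u^q)=(D^au)^q .
\end{equation}

A line $\ell\subseteq X$ through $P\in U$ lies in the tangent plane $T_PX$, which is not vertical. So $\ell$ is determined by the direction $v\in k^2\setminus\{0\}$ of its projection to the $(x,y)$-plane. We call $v$ the \emph{direction} of $\ell$. The expansion of $u|_\ell$ at $P$ is $u(P+tv)$.

We need a notion of degree which behaves well when $q$-th roots are taken.

\begin{definition}
For an integer $s\ge0$, let $W_s$ be the set of $u\in k[U]$ for which $(f_z^su)^e$ is the restriction of a polynomial of degree at most $sde$, for some $e\in\{1,p,p^2,\dots\}$. (If $p=0$ we take $e=1$.)
\end{definition}

\begin{lemma}\label{lem:weights}
\begin{enumerate}[{\rm (i)}]
\item The sets $W_s$ form an increasing sequence of vector spaces, with $x,y,z\in W_1$ and $W_sW_{s'}\subseteq W_{s+s'}$. If $u\in k[U]$, $q$ is a power of $p$ and $u^q\in W_{qs}$, then $u\in W_s$.
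\item $D^az\in W_{2|a|-1}$ for $|a|\ge1$.
\item Let $u\in W_s$, and let $\ell\subseteq X$ be a line which meets $U$. Then $f_z^su$ restricts to a polynomial of degree at most $sd$ in an affine parameter on $\ell$.
\item A non-zero $u\in W_s$ vanishes identically on at most $sd^2$ such lines.
\end{enumerate}
\end{lemma}

All of this is proved in Appendix~\ref{app}. Apart from B\'ezout's theorem, the only substantial result that we quote is Bertini's irreducibility theorem, which is valid in every characteristic.

\begin{theorem}\emph{\textbf{(Bertini \cite[Th\'eor\`eme 6.3]{Jou})}}\label{thm:bertini}
Let $U$ be an irreducible variety over $k$, and let $\phi:U\to k^3$ be a morphism whose image has dimension at least $2$. Then $\phi^{-1}(H)$ is irreducible for all $H$ in a non-empty open set of affine planes.
\end{theorem}

\subsection{Maps which send lines to lines}

For a vector $\psi$ of power series in $w=(w_1,w_2)$, let $\psi^{[j]}(w;v)$ denote the part of $\psi(w+v)$ which has degree $j$ in $v$.

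\begin{lemma}\label{lem:proj}
Let $n\ge2$ and $\psi\in k[[w]]^3$. Suppose that the first two components of $\psi$ have independent linear parts, and that
\begin{equation}\label{eq:collinear}
\psi^{[1]}(w;v)\wedge\psi^{[j]}(w;v)=0\qquad\text{for }2\le j\le n .
\end{equation}
Then there is a linear form $\omega$ such that
\[ \psi(w)=\psi(0)+\frac{\psi^{[1]}(0;w)}{1-\omega(w)}+O(w^{n+1}). \]
\end{lemma}

\begin{proof}
After an affine change of coordinates in the target we have $\psi=(w_1,w_2,0)+O(w^2)$. Setting $w=0$ in \eqref{eq:collinear} shows that the third component is $O(w^{n+1})$. We discard it, and regard $\psi$ as an element of $k[[w]]^2$. Since $v\wedge\psi^{[2]}(0;v)=0$, we have $\psi^{[2]}(0;v)=\omega(v)v$ for a linear form $\omega$. Put
\[ \chi=\frac{\psi}{1+\omega(\psi)}=w+O(w^3). \]

The series $\chi$ also satisfies \eqref{eq:collinear}. Indeed, write $\hat\psi=(1,\psi)$. Then \eqref{eq:collinear} says that
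\[ \det\big(\hat\psi(w),\ \hat\psi^{[1]}(w;v),\ \hat\psi(w+v)\big)\in(v_1,v_2)^{n+2}. \]
One obtains $(1,\chi)$ from $\hat\psi$ by applying a constant invertible matrix and multiplying by a unit. Both operations multiply the determinant by a unit.

Suppose now that $\chi=w+\theta(w)+O(w^{j+1})$, where $\theta$ is homogeneous of degree $j$ and $3\le j\le n$. Let $\partial_w\theta(v)$ be the derivative of $\theta$ at $v$ in the direction $w$. As $j-1\ge2$, we have
\[ \chi^{[1]}=v+O(w^2),\qquad \chi^{[j-1]}=\partial_w\theta(v)+O(w^2),\qquad \chi^{[j]}=\theta(v)+O(w). \]
So \eqref{eq:collinear}, with the indices $j$ and $j-1$, gives
\[ v\wedge\theta(v)=0\qquad\text{and}\qquad v\wedge\partial_w\theta(v)=0 . \]
Differentiate the first identity in the direction $w$ and subtract the second. The result is $w\wedge\theta(v)=0$, and hence $\theta=0$. By induction, $\chi=w+O(w^{n+1})$. The lemma follows because $\psi=\chi/(1-\omega(\chi))$.
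\end{proof}

\section{Proof of Theorem~\ref{thm:rigid}}\label{sec:rigid}

Note that $m>100$ and $d\le10^{-4}m^2$. Fix a family $\MM$ of $md^2$ lines as in the statement, and on each of them mark $md$ points which are $m$-stars.

Choose a point $P_\infty$ which lies on none of the tangent planes at the marked points, and a plane through $P_\infty$ which contains no marked point. Take affine coordinates $(x,y,z)$ in which this plane is at infinity and $P_\infty$ is the direction of the $z$-axis. In the notation of Section~\ref{sec:calc}, all the marked points then lie in $U$.

\begin{claim}\label{claim:vanish}
If $s<m$ and $u\in W_s$ vanishes at every marked point, then $u=0$.
\end{claim}

\begin{proof}
By Lemma~\ref{lem:weights}(iii), $u$ vanishes on each line of $\MM$. Now apply Lemma~\ref{lem:weights}(iv).
\end{proof}

\textbf{Step 1: Extracting a root of the Gauss map.} Let $j_0=\lfloor m/2\rfloor$ and $2\le j\le j_0$. The function $z$ is affine on each line. So at a marked point the binary form $z^{[j]}(v)$, of degree $j<m$, vanishes in $m$ directions and is therefore zero. Its coefficients lie in $W_{2j-1}$, so by Claim~\ref{claim:vanish} it is zero throughout $U$. Thus at every point of $U$ the Taylor series of $z$ is affine up to $O(w^{j_0+1})$. Consequently all derivatives of orders $1,\dots,j_0-1$ of the three functions
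\[ z_x,\qquad z_y,\qquad z-xz_x-yz_y \]
vanish.

These functions are not all constant, because $X$ is not a plane. It follows that $p>0$ and that all three are $p$-th powers. Let $q$ be the largest power of $p$ such that all three are $q$-th powers in $k[U]$. (It exists, since a $q$-th power has no Taylor terms of degrees $1,\dots,q-1$.) Write them as $\alpha^q,\beta^q,\gamma^q$, and put
\[ \phi=(\alpha,\beta,\gamma):U\to k^3 . \]
The tangent plane at $P\in U$ is then given by
\begin{equation}\label{eq:tangent}
z=\alpha(P)^qx+\beta(P)^qy+\gamma(P)^q .
\end{equation}
The maximality of $q$ means that $d\phi\neq0$. By \eqref{eq:frob}, one of our three functions has a non-zero derivative of order $q$, and so
\begin{equation}\label{eq:q}
q\ge j_0\ge m/3 .
\end{equation}

We record two bounds on degrees. By Lemma~\ref{lem:weights}(ii) and the Leibniz rule, the derivatives $D^{qa}$ of $\alpha^q,\beta^q,\gamma^q$ lie in $W_{2q|a|+2}\subseteq W_{q(2|a|+1)}$. Hence, by \eqref{eq:frob} and Lemma~\ref{lem:weights}(i),
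\begin{equation}\label{eq:phiweight}
D^a\alpha,\ D^a\beta,\ D^a\gamma\in W_{2|a|+1}\qquad\text{for all }a\in\mathbb N^2 .
\end{equation}
Moreover, implicit differentiation gives
\begin{equation}\label{eq:gauss}
f_z\cdot(1,\alpha^q,\beta^q,\gamma^q)=(f_z,\ -f_x,\ -f_y,\ xf_x+yf_y+zf_z),
\end{equation}
and the polynomials on the right have degree at most $d$. So on any line of $X$ which meets $U$, each component of $\phi$ is a rational function of degree at most $d/q$.

\medskip
\textbf{Step 2: The map $\boldsymbol\phi$ sends lines to lines, and has rank two.} Let $\ell\subseteq X$ be a line through $P\in U$ with direction $v$. The plane \eqref{eq:tangent} at any point of $\ell\cap U$ contains $\ell$. Taking $q$-th roots, we see that the functions
\begin{equation}\label{eq:const}
v_1^{1/q}\alpha+v_2^{1/q}\beta\qquad\text{and}\qquad x(P)^{1/q}\alpha+y(P)^{1/q}\beta+\gamma
\end{equation}
are constant on $\ell\cap U$. In particular, $\phi(\ell\cap U)$ is contained in a line.

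Let $J=\alpha_x\beta_y-\alpha_y\beta_x\in W_6$. Suppose that $J(P)=0$ at a marked point $P$. Then $(d\alpha,d\beta)=(a\mu,b\mu)$ at $P$, for a linear form $\mu$ and scalars $(a,b)\neq(0,0)$. By \eqref{eq:const}, the direction of each line of $X$ through $P$ satisfies
\[ \mu(v)\,\big(av_1^{1/q}+bv_2^{1/q}\big)=0 . \]
If $\mu\ne0$, this allows at most two directions. So $d\alpha=d\beta=0$ at $P$, and the second function in \eqref{eq:const} shows that $d\gamma=0$ at $P$ as well. If $J$ were identically zero, then Claim~\ref{claim:vanish} would give $d\phi=0$, which is false. Hence $J\neq0$.

We call a marked point \emph{good} if $J$ does not vanish there, and a line of $\MM$ \emph{good} if $J$ does not vanish identically on it. Every good point lies on a good line. By Lemma~\ref{lem:weights} there are at least $(m-6)d^2\ge2$ good lines, and each has at least $(m-6)d$ good points.

Let $\NN$ be the set of all lines of $X$ which pass through a good point. It is finite, since the lines through a smooth point $P$ lie in the curve $X\cap T_PX$. The \emph{hairbrush} of a good line $\ell$ is the set of the other lines of $X$ through the good points of $\ell$. It contains at least
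\begin{equation}\label{eq:brush}
(m-1)(m-6)d\ge m^2d/2
\end{equation}
lines.

\medskip
\textbf{Step 3: The map $\boldsymbol\phi$ is projective on lines.} Let $n=\lfloor m/4\rfloor$ and $2\le j\le n$. Each component of $\phi^{[1]}(v)\wedge\phi^{[j]}(v)$ is a binary form of degree $j+1<m$. By \eqref{eq:phiweight} its coefficients lie in $W_{2j+4}$, and $2j+4<m$. At a marked point it vanishes in $m$ directions, by Step~2. So by Claim~\ref{claim:vanish} it is zero throughout $U$.

Lemma~\ref{lem:proj} now applies at every $P\in U$ with $J(P)\neq0$. It provides a linear form $\omega_P$ such that
\begin{equation}\label{eq:osculate}
\phi(P+w)=\phi(P)+\frac{d\phi_P(w)}{1-\omega_P(w)}+O(w^{n+1}).
\end{equation}
Comparing quadratic terms gives $\phi^{[2]}=\omega\,\phi^{[1]}$. The coefficients of $\omega$ are therefore given by
\begin{equation}\label{eq:omega}
J\omega_1=\beta_yD^{(2,0)}\alpha-\alpha_yD^{(2,0)}\beta,\qquad
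J\omega_2=\alpha_xD^{(0,2)}\beta-\beta_xD^{(0,2)}\alpha ,
\end{equation}
and in particular $J\omega_1,J\omega_2\in W_8$.

Let $\ell\subseteq X$ be a line through such a point $P$, with direction $v$. Then
\begin{equation}\label{eq:exact}
\phi(P+tv)=\phi(P)+\frac{t\,d\phi_P(v)}{1-t\,\omega_P(v)}
\end{equation}
as rational functions of $t$. Indeed, by Step~1 each component of the difference of the two sides has degree at most $d/q+1\le 3d/m+1\le n$, and by \eqref{eq:osculate} it vanishes to order at least $n+1$ at $t=0$.

Since $d\phi_P(v)\neq0$, it follows that $\phi$ is injective on $\ell\cap U$. Thus \emph{on a line of $\NN$, distinct points of $U$ have distinct tangent planes.}

\medskip
\textbf{Step 4: Preimages of planes are planar.} For $\lambda\in k^4$ let
\[ h=\lambda_0+\lambda_1\alpha+\lambda_2\beta+\lambda_3\gamma\in W_1 . \]
We say that $\lambda$ is \emph{general} if the following hold.
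\begin{enumerate}[(a)]
\item On each $\ell\in\NN$ the function $h$ has exactly one zero $R(\ell)$ in $U$, and this point lies on no other line of $\NN$.
\item The zero set of $h$ in $U$ is an irreducible curve.
\end{enumerate}
By \eqref{eq:exact}, $\phi$ maps $\ell\cap U$ bijectively onto a cofinite subset of a line. So (a) holds on a non-empty open set of $\lambda$. The same is true of (b), by Theorem~\ref{thm:bertini} and the fact that $J\neq0$. Observe that (a) prevents $h$ from vanishing at a good point.

Fix a general $\lambda$, and let $\Delta\subseteq\PP^3$ be the closure of the curve in (b). By \eqref{eq:gauss}, $f_zh^q$ is the restriction of a polynomial of degree at most $d$, and it vanishes to order at least $q$ along $\Delta$. B\'ezout's theorem and \eqref{eq:q} give
\begin{equation}\label{eq:Delta}
\deg\Delta\le d^2/q\le3d^2/m .
\end{equation}

\textbf{Step 4a: The secants.} Put $\eta=dh-h\omega$. Let $P\in U$ satisfy $J(P)h(P)\neq0$, and let $V_P$ be the plane
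\[ h(P)+\eta_P\big(x-x(P),\,y-y(P)\big)=0 , \]
understood as the plane at infinity if $\eta_P=0$. It does not contain $P$, and so
\[ \Lambda_P=V_P\cap T_PX \]
is a line which misses $P$. If $\ell\in\NN$ passes through $P$ and has direction $v$, then \eqref{eq:exact} gives
\begin{equation}\label{eq:h}
h(P+tv)=\frac{h(P)+t\,\eta_P(v)}{1-t\,\omega_P(v)} .
\end{equation}
Hence $R(\ell)\in\Lambda_P$. In particular, \emph{if $P$ is good, then $\Lambda_P$ contains at least $m$ points of $\Delta$.}

\medskip
\textbf{Step 4b: The cones.} Let $\ell$ be a good line, and let $P$ range over the points of $\ell\cap U$ at which $Jh\ne0$. The lines $\Lambda_P$ all pass through $R(\ell)$. They are distinct, because $\ell$ and $\Lambda_P$ span $T_PX$. The closure of their union is therefore an irreducible cone $C_\ell$ with vertex $R(\ell)$.

\begin{claim}\label{claim:cone}
$\deg C_\ell\le55d/m$.
\end{claim}

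\begin{proof}
After multiplication by $J$, the coefficients of $V_P$ lie in $W_{10}$, by \eqref{eq:phiweight} and \eqref{eq:omega}. So along $\ell$ they are proportional to polynomials of degree at most $10d$. By \eqref{eq:gauss}, those of $T_PX$ are proportional to polynomials of degree at most $d$. The Pl\"ucker coordinates of $\Lambda_P$ are thus given by polynomials of degree at most $11d$.

In Pl\"ucker coordinates the lines through $R(\ell)$ form a plane. So $P\mapsto\Lambda_P$ extends to a morphism $\pi$ from $\ell$ onto a plane curve $\Gamma$, where $\deg\Gamma=\deg C_\ell$ and
\[ \deg\pi\cdot\deg\Gamma\le11d . \]
Here $\deg\pi$ is the degree of the extension of function fields. Since $n-1\ge m/5$, it is enough to prove that $\deg\pi\ge n-1$.

Choose $P_0\in\ell\cap U$ such that $Jh(P_0)\neq0$ and $\pi(P_0)$ is a smooth point of $\Gamma$, and use local coordinates $w$ at $P_0$. Put
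\[ a(w)=h(P_0)+\eta_{P_0}(w),\qquad b(w)=1-\omega_{P_0}(w). \]
Suppose for a moment that the error term in \eqref{eq:osculate} at $P_0$ were absent. Then $\phi$ would be a vector of affine functions divided by $b$, so that $\phi^{[2]}=-(db/b)\,\phi^{[1]}$. We would have
\[ h=a/b,\qquad\omega=-db/b,\qquad\eta=da/b . \]
In running coordinates $w'$, the left-hand side of the equation of $V_{P_0+w}$ would then be
\[ \frac{a(w)+da(w'-w)}{b(w)}=\frac{a(w')}{b(w)} , \]
which depends on $w$ only through a scalar factor.

By \eqref{eq:omega}, the coefficients of $V_P$ involve derivatives of $\phi$ of order at most two, with only $J$ in the denominator. Restoring the error term therefore changes them by $O(w^{n-1})$. The coefficients of $T_PX$ in \eqref{eq:tangent} are constant up to $O(w^q)$, and $q\ge n$. So, as a map into projective space, $\pi$ is constant up to $O(t^{n-1})$ at $P_0$. Its ramification index there is at least $n-1$, and hence so is its degree.
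\end{proof}

\textbf{Step 4c: Comparison of two cones.} For each $\ell'$ in the hairbrush of a good line $\ell$, the point $R(\ell')$ lies in $\Delta\cap C_\ell$. By (a) and \eqref{eq:brush}, this gives at least $m^2d/2$ distinct points. On the other hand, by \eqref{eq:Delta} and Claim~\ref{claim:cone},
\[ \deg\Delta\cdot\deg C_\ell\le165\,d^3/m^2<m^2d/2 . \]
Since $\Delta$ is irreducible, B\'ezout's theorem shows that $\Delta\subseteq C_\ell$.

Now take distinct good lines $\ell_1$ and $\ell_2$. For each good point $P\in\ell_2$, the line $\Lambda_P$ contains at least $m$ points of $\Delta\subseteq C_{\ell_1}$. As $\deg C_{\ell_1}\le55d/m<m$, this line lies in $C_{\ell_1}$. The lines $\Lambda_P$ are distinct and pass through $R(\ell_2)\neq R(\ell_1)$, so one of them misses the vertex of $C_{\ell_1}$. The cone contains the plane spanned by this line and the vertex, and by irreducibility it equals that plane. We conclude that $\Delta$ \emph{lies in a plane} $\Pi_\lambda$.

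We shall also need to know that $\Pi_\lambda$ contains no good point. Suppose that it contained a good point of a good line $\ell$. It contains $R(\ell)$, so it would contain $\ell$. It also contains $\Lambda_P$ for every good $P\in\ell$, so it would equal $T_PX$ for all such $P$. This contradicts Step~3.

\medskip
\textbf{Step 5: The map $\boldsymbol\phi$ is linear.} Choose a basis $\lambda^0,\dots,\lambda^3$ of $k^4$ consisting of general vectors. Let $h_i$ be the corresponding functions, and let $l_i=0$ be an affine equation of $\Pi_{\lambda^i}$. Neither $h_i$ nor $l_i$ vanishes at a good point.

Let $\ell\in\NN$ pass through the good point $P$. Both $l_i|_\ell$ and the numerator in \eqref{eq:h} for $h_i$ are non-zero affine functions of $t$, and they have a common zero. So they are proportional. The denominator in \eqref{eq:h} does not depend on $i$. It follows that
\[ \frac{h_i\,l_0}{h_0\,l_i} \]
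is constant on each line of $\NN$.

This function is regular at the good points, so it takes a single value $\kappa_i$ on a fixed good line and on the whole of its hairbrush. Thus $h_il_0-\kappa_ih_0l_i\in W_2$ vanishes on at least $m^2d/2>2d^2$ lines. By Lemma~\ref{lem:weights}(iv) it is zero.

Hence $(h_0,\dots,h_3)$ is proportional to $(\kappa_0l_0,\dots,\kappa_3l_3)$ on $X$. After a change of basis we obtain polynomials $L_0,\dots,L_3$ of degree at most one such that
\[ (1:\alpha:\beta:\gamma)=(L_0:L_1:L_2:L_3) \]
on a dense open subset of $X$. Each point lies on its own tangent plane, so \eqref{eq:tangent} shows that
\begin{equation}\label{eq:final}
xL_1^q+yL_2^q+L_3^q-zL_0^q=0\qquad\text{on }X .
\end{equation}

Finally, the $L_i$ are linearly independent. Otherwise there would be a linear relation between $1,\alpha,\beta,\gamma$, and all the planes \eqref{eq:tangent} would pass through one point of $\PP^3$. By Step~3 each line of $\NN$ is the intersection of two of these planes, so it would contain that point. Every good point would then be equal to that point, which is absurd.

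The homogenisation of \eqref{eq:final} is therefore of the form $x^TAx^{(q)}=0$ with $A$ invertible. By Lemma~\ref{lem:herm} it defines a Hermitian surface. This surface is irreducible and contains $X$, so it equals $X$. \qed

\section{Preliminaries for the inverse Kakeya Theorem~\ref{thm:main}}\label{sec:pre2}

\subsection{The parameters}

Let $\LL$ be a family of $L\ge N$ lines in $\F^3$, and let $S$ be a finite set with at least $N$ points on each of them. Put
\[ r=\frac{NL}{|S|},\qquad D_0=\frac{|S|}{N^2},\qquad \rho=\min\Big\{r,\frac N{D_0}\Big\}=\frac{N\min\{L,N^2\}}{|S|}. \]
One should think of $r$ as the number of lines through a point, and of $D_0$ as the degree of a surface containing the lines. Any $N$ of the lines cover at least $N^2-\binom N2$ points of $S$, so $D_0\ge1/2$. Since $L=rND_0$, we have
\begin{equation}\label{eq:params}
D_0\le N/\rho,\qquad ND_0\le L/\rho,\qquad D_0^2\le L/\rho^2 .
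\end{equation}

\subsection{Degree reduction}

The following lemma uses the random sampling argument of Guth and Katz \cite{GK}. We give the proof because we need the precise dependence on $|S|$.

\begin{lemma}\label{lem:reduce}
Let $0<\delta<1$, and suppose that $\rho$ is sufficiently large in terms of $\delta$. Then some surface of degree $\lesssim_\delta D_0$ contains all but at most $\delta L$ lines of $\LL$.
\end{lemma}

\begin{proof}
Put $B=64/\delta$, $A=1536B/\delta$ and $D=\lceil AD_0\rceil\le3AD_0$. By counting coefficients, any family of at most $D^2/6$ lines lies on a surface of degree at most $D$. We may therefore assume that $\sigma=D^2/(24L)$ is less than $1$. Select each line of $\LL$ independently with probability $\sigma$. With probability at least $3/4$, no more than $D^2/6$ lines are selected.

Call a point of $S$ \emph{popular} if it lies on at least $\delta r/8$ lines of $\LL$. The other points account for at most $\delta NL/8$ incidences. So all but at most $\delta L/4$ lines contain at least $N/2$ popular points. Let $\ell$ be such a line, and let $Y_\ell$ be the number of its popular points which lie on a selected line other than $\ell$.

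Since $r\ge\rho$ is large, each popular point of $\ell$ lies on at least $\delta r/16$ other lines. It is therefore counted with probability at least $\frac12\min\{1,\sigma\delta r/16\}$. Hence
\[ \mathbb EY_\ell\ge\frac N4\min\Big\{1,\frac{\sigma\delta r}{16}\Big\}=\min\Big\{\frac N4,\frac{\delta D^2}{1536D_0}\Big\}\ge BD , \]
where we have used \eqref{eq:params} and the largeness of $\rho$. Distinct points of $\ell$ involve disjoint sets of other lines, so $Y_\ell$ is a sum of independent indicator variables. By Chebyshev's inequality, the probability that $Y_\ell\le D$ is at most $4/\mathbb EY_\ell\le\delta/16$.

With probability at least $3/4$, then, at most $\delta L/4$ of these lines have $Y_\ell\le D$. Fix a selection for which both favourable events occur, and a surface of degree at most $D$ containing the selected lines. This surface contains every line with $Y_\ell>D$.
\end{proof}

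\subsection{Singular points}

\begin{lemma}\label{lem:sing}
Let $Z$ be a surface of degree $D$. At most $D^2$ lines lie in its singular locus, and any other line of $Z$ contains at most $D$ singular points.
\end{lemma}

\begin{proof}
Let $F$ be a square-free form defining $Z$. Since $k$ is algebraically closed, each component of $Z$ contains a smooth point. So a general linear combination of the partial derivatives of $F$ vanishes on no component, and B\'ezout's theorem gives the first assertion. On any other line of $Z$ some partial derivative is not identically zero, which gives the second.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

We prove the following more detailed statement.

\begin{theorem}\emph{\textbf{(Inverse Kakeya theorem)}}\label{thm:detailed}
For each $0<\epsilon<1$ there is $c_\epsilon>0$ with the following property. Let $\LL$ be a family of $L\ge N$ lines in $\F^3$, let $S$ have at least $N$ points on each of them, and suppose that
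\begin{equation}\label{eq:hyp}
|S|\le c_\epsilon N^{4/3}\min\{L,N^2\}^{2/3}.
\end{equation}
Then there are surfaces $X_1,\dots,X_s$, each a plane or a Hermitian surface, and disjoint families $\LL_i\subseteq\LL$ of lines contained in $X_i$, such that
\begin{enumerate}[{\rm (i)}]
\item $\sum_i|\LL_i|\ge(1-\epsilon)L$ and $\sum_i\deg X_i\lesssim_\epsilon|S|/N^2$;
\item $|\LL_i|>N\deg X_i$ and $\deg X_i\le N$;
\item each line of $\LL_i$ has at least $N/2$ points of $S$ which lie on two or more lines of $X_i$.
\end{enumerate}
\end{theorem}

\begin{proof}
Put $\delta=\epsilon/7$. The hypothesis \eqref{eq:hyp} is equivalent to
\begin{equation}\label{eq:hyp2}
D_0\le c_\epsilon^3\rho^2 .
\end{equation}
As $D_0\ge1/2$, we can make $\rho$ as large as we please by taking $c_\epsilon$ small.

\medskip
\textbf{Step 1: Finding a surface.} By Lemma~\ref{lem:reduce}, a surface $Z$ of degree $D\lesssim_\epsilon D_0$ contains all but at most $\delta L$ of the lines. For large $\rho$, the inequalities \eqref{eq:params} give
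\[ D\le\delta N,\qquad ND\le\delta L,\qquad D^2\le\delta L . \]
Let $\LL'$ consist of the lines of $\LL$ which lie in $Z$ but not in its singular locus. By Lemma~\ref{lem:sing}, $|\LL'|\ge(1-2\delta)L$.

\medskip
\textbf{Step 2: Finding the stars.} Call a point of $S$ \emph{poor} if it lies on fewer than $\delta r$ lines of $\LL'$. The poor points have at most $\delta r|S|=\delta NL$ incidences with $\LL'$. So at most $4\delta L$ lines of $\LL'$ contain more than $N/4$ of them. Let $\LL''$ consist of the remaining lines of $\LL'$.

By Lemma~\ref{lem:sing}, each $\ell\in\LL''$ has at least $N-N/4-D\ge N/2$ points of $S$ which are smooth on $Z$ and are not poor. A smooth point lies on only one irreducible component of $Z$, and this component contains every line of $Z$ through the point. So $\ell$ lies on a unique component, and these points are $\lceil\delta r\rceil$-stars of it.

\medskip
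\textbf{Step 3: Identifying the components.} Discard each component $X$ which contains at most $N\deg X$ lines of $\LL''$. This loses at most $ND\le\delta L$ lines. Let $X_1,\dots,X_s$ be the other components, and let $\LL_i$ be the set of lines of $\LL''$ in $X_i$. Since we may assume that $\delta r\ge2$, properties (i), (ii) and (iii) hold.

Suppose that $X_i$ has degree $d\ge2$, and put
\[ m=\big\lfloor\min\{\delta r,\ N/(2D)\}\big\rfloor . \]
Then $X_i$ contains more than $Nd\ge md^2$ lines, each carrying at least $N/2\ge md$ $m$-stars. By \eqref{eq:hyp2},
\[ m\gtrsim_\epsilon\rho\ge c_\epsilon^{-3/2}D_0^{1/2}\gtrsim_\epsilon c_\epsilon^{-3/2}\sqrt d , \]
with implicit constants independent of the choice of $c_\epsilon$. So $m\ge100\sqrt d$ if $c_\epsilon$ is small enough, and Theorem~\ref{thm:rigid} shows that $X_i$ is Hermitian.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
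Apply Theorem~\ref{thm:detailed} with $L=N^2$. A plane of $\PP^3$ which contains two lines of $\LL$ is defined over $\F$. So by (ii) none of the $X_i$ is a plane. By (iii) and Lemma~\ref{lem:herm}(ii), the order of $X_i$ satisfies $q_i^2+1\ge N/2$. The remaining assertions are contained in (i).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:finite}]
Take $N=Q$, and let $X=X_i$ be one of the Hermitian surfaces just obtained, with equation $x^TAx^{(q)}=0$. Since $Q^2/2\le|S|\le c_\epsilon Q^{8/3}$, we may assume that $Q\ge8$.

By (ii), $X$ contains more than $(\deg X)^2$ lines defined over $\F_Q$. It shares them with each of its Galois conjugates, so by B\'ezout's theorem it equals these conjugates. After scaling one entry to be $1$, we therefore have $A\in GL_4(\F_Q)$. Put $B=(A^{(q)})^{-1}A^T$.

Parametrise a line of $\LL_i$ as $x=a+tb$, with $a,b\in\F_Q^4$. By (iii) and Lemma~\ref{lem:herm}(ii), there are at least $Q/2$ values $t\in\F_Q$ for which
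\[ a^{(q^2)}+t^{q^2}b^{(q^2)}\quad\text{is proportional to}\quad Ba+tBb . \]
These two expressions thus parametrise the same line. So there is a M\"obius transformation $M$ such that $t^{q^2}=M(t)$ for all these $t$.

Suppose that the automorphism $t\mapsto t^{q^2}$ of $\F_Q$ is not the identity. Then either it or its inverse has the form $t\mapsto t^e$ with $1<e\le\sqrt Q$. Our equation becomes $t^e=M(t)$ in the first case, and $u^e=M^{-1}(u)$ with $u=t^{q^2}$ in the second. Either way it has at most $\sqrt Q+1<Q/2$ solutions, a contradiction. So $q^2$ is a power of $Q$. Since $q<\deg X\le Q$, we obtain $q^2=Q$.

It follows that $B$ fixes at least three points of each line of $\LL_i$, so each of these lines lies in an eigenspace of $B$. If $B$ were not a scalar, its eigenspaces would lie in at most four planes. These contain at most $4\deg X$ lines of $X$, contrary to (ii). Hence $A^T=\kappa A^{(q)}$ for a scalar $\kappa$. Applying this identity twice gives $\kappa^{q+1}=1$, and so $\kappa=\mu^{q-1}$ for some $\mu\in\F_Q$. The matrix $\mu A$ has the required symmetry. Finally, (i) bounds the number of surfaces.
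\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sharp}]
The configuration is that of Ellenberg and Hablicsek \cite{EH}; the point to be added is that it avoids Hermitian surfaces. For $w=(x,y)$ and $w'=(x',y')$, write $[w,w']=xy'-yx'$. Let $\Tr$ be the trace from $\F_{q^3}$ to $\F_q$, and put
\[ S=\big\{(w,z)\in\F_{q^3}^3:\ \Tr\big(z+[w,w^{(q)}]\big)=0\big\}, \]
so that $|S|=q^8$.

Given $(w,z)\in S$ and $v\in\F_q^2\setminus\{0\}$, let $\tau=[v,w]$. Replacing $w$ by $w+tv$ adds $t\tau^q-t^q\tau$ to $[w,w^{(q)}]$, and this has the same trace as $t(\tau^q-\tau^{q^2})$. Hence the line through $(w,z)$ with direction vector $(v,\tau^{q^2}-\tau^q)$ lies in $S$. We obtain $q+1$ lines through each point, and $q^6+q^5\ge N^2$ lines in all.

The set $S$ lies in the zero set of
\[ F=z+z^q+z^{q^2}+[w,w^{(q)}]+[w^{(q)},w^{(q^2)}]+[w^{(q^2)},w]. \]
This polynomial has degree $q^2+q<q^3$, so it vanishes identically on each of our lines. Its gradient is
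\[ \big(y^q-y^{q^2},\ x^{q^2}-x^q,\ 1\big), \]
which is never zero. Along one of the lines the gradient equals a constant vector plus $(t^q-t^{q^2})(v_2,-v_1,0)$. So the tangent plane is not constant along the line, but it is the same at $t=0$ and $t=1$. By Lemma~\ref{lem:herm}(i), a component of $\{F=0\}$ containing the line is neither a plane nor a Hermitian surface.

By B\'ezout's theorem, a plane or Hermitian surface $X$ therefore contains at most $(q^2+q)\deg X$ of the lines. Since $q^2+q\le\min\{N,2N^{2/3}\}$, any $N^2$ of them form, together with $S$, the required configuration.
\end{proof}

\begin{remark}\label{rem:sharp}
Some component of $\{F=0\}$, of degree $d\le q^2+q$, contains at least $q^4d$ of the lines above. Each of these carries $q^3$ points which are $(q+1)$-stars. So this component satisfies the counting hypotheses of Theorem~\ref{thm:rigid} with $m=\lfloor q/2\rfloor\gtrsim\sqrt d$, and yet it is neither a plane nor Hermitian. The condition $m\ge100\sqrt d$ is thus optimal up to the value of the constant.
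\end{remark}

\appendix
\section{Appendix: Hasse calculus on a surface}\label{app}

We keep the notation of Section~\ref{sec:calc}, so that $k[U]=k[x,y,z,1/f_z]/(f)$.

\subsection{The Hasse derivative}

Expand
\[ f(x+v_1,y+v_2,z+\zeta)=\sum_{b\in\mathbb N^2,\ j\ge0}f_{b,j}\,v^b\zeta^j . \]
The $f_{b,j}$ are polynomials of degree at most $d$, with $f_{0,0}=f$ and $f_{0,1}=f_z$. Over $k[U]$, the vanishing of this expression is equivalent to
\begin{equation}\label{eq:recursion}
\zeta=-\sum_{2|b|+j\ge2}\frac{f_{b,j}}{f_z}\,v^b\zeta^j .
\end{equation}
This recursion has a unique solution $\zeta(v)\in k[U][[v]]$ without constant term. For $u\in k[U]$, define $D^au\in k[U]$ by
\[ u\big(x+v_1,\,y+v_2,\,z+\zeta(v)\big)=\sum_aD^au\;v^a . \]
Evaluating the coefficients at $P\in U$ gives the Taylor series of $u$ at $P$.

If instead we expand the coefficients of $z+\zeta(v)$ at $P$, we obtain a series $g(w,v)$ with constant term $z(P)$ such that
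\[ f\big(x(P)+w_1+v_1,\ y(P)+w_2+v_2,\ g\big)=0 . \]
As $f_z(P)\neq0$ there is only one such series, namely $z(P+w+v)$. It follows that the Taylor series of $D^au$ is the coefficient of $v^a$ in $u(P+w+v)$. The usual rules for power series therefore hold in $k[U]$. These include the Leibniz rule, the identity \eqref{eq:frob}, and the fact that $D^aD^b$ is an integer multiple of $D^{a+b}$.

Suppose that $du=0$. If $p=0$, then the Taylor series of $u$ is constant, and so is $u$. If $p>0$, then the function field $K$ of $X$ is separable over $k(x,y)$, and so the monomials $x^iy^j$ with $0\le i,j<p$ form a basis of $K$ over $K^p$. Differentiation is $K^p$-linear, so writing $u$ in this basis shows that $u\in K^p$. The $p$-th root of $u$ lies in $k[U]$, because $U$ is smooth and hence normal.

\subsection{Proof of Lemma~\ref{lem:weights}}

(i) If an exponent $e$ is admissible in the definition of $W_s$, then so is any larger power of $p$. We may thus use a common exponent for any two functions. The assertions now follow from the additivity of $u\mapsto u^e$ and the bound $\deg f_z\le d-1$.

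(ii) We use induction on $|a|$. By \eqref{eq:recursion}, $D^az$ is a sum of terms
\[ -\frac{f_{b,j}}{f_z}\,D^{a_1}z\cdots D^{a_j}z,\qquad b+a_1+\dots+a_j=a, \]
in which $2|b|+j\ge2$ and $1\le|a_i|<|a|$. Since $f_{b,j}/f_z\in W_1$, such a term lies in $W_s$ for
\[ s=1+2(|a|-|b|)-j\le2|a|-1 . \]

(iii) The restriction of $f_z^su$ is a rational function of one variable whose $e$-th power is a polynomial of degree at most $sde$. It is therefore a polynomial of degree at most $sd$.

(iv) Let $G$ be a polynomial of degree at most $sde$ which restricts to $(f_z^su)^e$. It does not vanish on $X$. It vanishes to order at least $e$ along each line in question, and these lines meet the smooth locus of $X$. By B\'ezout's theorem, there are at most $d\deg G/e\le sd^2$ of them. \qed

\end{document}
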